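\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sc}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{On the Betti numbers of moduli spaces of simple quiver representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the MPS degeneration formula to homology, for moduli spaces of stable quiver representations of arbitrary dimension vector. For symmetric quivers the resulting abelian problem is governed by spanning trees, and we obtain a closed formula for all Betti numbers. It covers the moduli spaces of simple representations of free algebras and of free groups. The same degeneration proves the conjecture that the number of absolutely simple representations of a free algebra over $\mathbb F_q$ is a polynomial in $q-1$ with non-negative coefficients.
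\end{abstract}
\maketitle

\section{Introduction}
\noindent The degeneration formula of Manschot, Pioline and Sen \cite{mps}, or MPS formula, expresses the Poincar\'e polynomial of a smooth projective quiver moduli space through moduli spaces in which every vertex has dimension one. Weist \cite{wei} combined it with torus localization and so turned the Euler characteristic into a weighted count of spanning trees. In both papers the dimension vector is coprime, so that the Betti numbers are also accessible by counting points \cite{re03}.

For other dimension vectors, the moduli space $M^s_d$ of stable representations is still smooth, but its cohomology need not be pure and point counts no longer determine it. The basic example is the moduli space $B_{m,n}$ of simple $n$-dimensional representations of the free algebra on $m$ generators. It consists of the $m$-tuples generating the algebra of $n\times n$ matrices, up to conjugation, and it classifies Azumaya algebras with $m$ generators \cite{frw}.

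Several invariants of these spaces are known. Their points over finite fields are counted in \cite{re06,mr09}. For symmetric quivers, the Donaldson--Thomas invariants of \cite{ks,efi} give their Chow groups \cite{fr} and the intersection cohomology of the semistable moduli spaces \cite{mere}. To our knowledge, the Betti numbers have remained unknown. For $n=2$, Gant and Williams \cite{gw} treat $B_{2,2}$ and determine the rational cohomology of $B_{m,2}$ in degrees below $4m-6$. For the irreducible character varieties of free groups, one knows the point counts \cite{mr15} and the homotopy groups in a range \cite{flr}.

In this paper we determine the Betti numbers of $M_d^s$ for every symmetric quiver, every stability $\Theta$ and every dimension vector. This includes both families of examples. Put
\[p_d(u)=\sum_i\dim H^i(M_d^s,\Q)\,(-u)^{2-2\Sc dd-i},\qquad \mathsf T(x^d)=(-u)^{-\Sc dd}x^d,\]
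and let $\Omega_d(u)$ be the Donaldson--Thomas invariants, normalized as in \eqref{dt}. Theorem \ref{main} states that
\[\Exp\Big(\frac{-u^{-1}}{1-u^{-2}}\sum_{\Theta(d)=0}p_d(u)x^d\Big)=\mathsf T\,\Exp\Big(\frac{-u}{1-u^{-2}}\sum_{\Theta(d)=0}\Omega_d(u)x^d\Big).\]
For instance, $B_{2,3}$ has Poincar\'e polynomial $1+t^3+t^4+t^5$, whereas its counting polynomial $q^{10}-q^8$ has only two terms.\\

In the third section we prove a homological MPS formula for arbitrary quivers. The point is to degenerate the whole level set of the moment map, including its strictly semistable points, and to separate the stable part afterwards.

The fourth section solves the abelian problem for symmetric quivers and gives the formula above. As in \cite{wei}, a specialization of the answer is a sum over trees with weights $\pm1/l^2$. Here it computes the total Betti number.

The last section deals with the conjecture, see \cite{re08,mr09}, that the counting polynomial of $B_{m,n}$ lies in $\N[q-1]$. We prove this for every quiver with a loop at each vertex, and we show that it can fail without loops.

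\section{Recollections and Notation}
\noindent Let $Q$ be a finite quiver with vertex set $I$ and $m_{ij}$ arrows from $i$ to $j$. It is symmetric if $m_{ij}=m_{ji}$ for all $i,j$. The Euler form is $\Sc de=\sum d_ie_i-\sum m_{ij}d_ie_j$. For $d\in\N^I$ let $R_d$ be the space of complex representations of dimension $d$, and let $K_d=\prod_iU(d_i)$. We write
\[|d|=\sum_i d_i,\qquad r_d=\dim_\C R_d,\qquad k_d=\dim_\R K_d,\qquad\text{so that }\Sc dd=k_d-r_d.\]

Fix a linear form $\Theta(d)=\sum\Theta_id_i$ with $\Theta_i\in\Z$, and put $\Lambda=\{d\neq0\mid\Theta(d)=0\}$. A representation of dimension $d\in\Lambda$ is stable if $\Theta(\underline{\dim}\,U)>0$ for all proper subrepresentations $U\neq0$. For a fixed dimension vector every slope stability can be written in this way, and for $\Theta=0$ stable means simple. The moduli space $M_d^s$ is empty or smooth of dimension $1-\Sc dd$.

Let $\mathfrak p_d$ be the space of tuples $h=(h_i)$ of Hermitian $d_i\times d_i$ matrices. For $d\in\Lambda$ define
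\[f(X,h)=\sum_{\alpha:i\to j}\tr\big((h_jX_\alpha-X_\alpha h_i)X_\alpha^*\big)-\sum_i\Theta_i\tr h_i,\qquad Z_d=\{X\in R_d\mid f(X,\cdot)=0\}.\]
We use the following result of King \cite[Section 6]{kin}.

\begin{thm}\label{king}
A representation is isomorphic to a point of $Z_d$ if and only if it is a direct sum of stable representations with dimension vectors in $\Lambda$. Isomorphic points of $Z_d$ lie in the same $K_d$-orbit. On the stable locus $Z_d^s$ the stabilizers are the scalars, and $Z_d^s/K_d$ is homeomorphic to $M_d^s$.
\end{thm}

Let $U$ be a subrepresentation of $X\in Z_d$, and take for $h$ the orthogonal projection onto $U$. Then $f(X,h)=0$ says that $\Theta(\underline{\dim}\,U)$ is the squared norm of the component of $X$ from $U^\perp$ to $U$. Hence every $X\in Z_d$ is an \emph{orthogonal} sum of points of various $Z_e^s$.\\

The split quiver $\bar Q$ has $d_i$ vertices over each $i\in I$, and one arrow for each matrix entry of a point of $R_d$. Thus $R_d$ is the space of representations of $\bar Q$ of dimension $(1,\ldots,1)$. Let $T\subset K_d$ be the diagonal torus, $N(T)$ its normalizer, $W=W_d=\prod S_{d_i}$ the Weyl group, and $\mathfrak t=\R^{\bar Q_0}\subset\mathfrak p_d$ the diagonal matrices. For $h\in\mathfrak t$ we have
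\begin{equation}\label{fdiag}
f(X,h)=\sum_{\alpha:a\to b\text{ in }\bar Q}(h_b-h_a)|X_\alpha|^2-\Theta(h),
\end{equation}
where $\Theta(h)=\sum\Theta_i\tr h_i$. The level set belonging to $\bar Q$ is $\bar Z_d=\{X\mid f(X,\cdot)|_{\mathfrak t}=0\}$.\\

All homology has rational coefficients. For a compact Lie group $G$ and a locally compact semialgebraic $G$-space $Y$ we use equivariant Borel--Moore homology, compare \cite{eg}, graded by
\[H_i[Y/G]=H^{BM}_{i+\dim E}\big((E\times Y)/G\big).\]
Here $E$ is a compact oriented manifold of even dimension, sufficiently highly connected in terms of $i$, on which $G$ acts freely preserving the orientation. For example, $H[pt/U(1)]$ is one-dimensional in each of the degrees $-1,-3,\ldots$.

These groups are $H^*(BG)$-modules. They have long exact sequences for closed invariant subsets, Thom isomorphisms, and K\"unneth isomorphisms obeying the Koszul sign rule. Moreover, $H[(G\times_{G'}Y)/G]=H[Y/G']$ for a closed subgroup $G'$, and passing from a normal subgroup of finite index to $G$ amounts to taking invariants. We need three further standard facts. The first two follow from the Leray spectral sequence with compact supports.
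\begin{itemize}
\item[(H1)] A proper equivariant map with $\Q$-acyclic fibres induces an isomorphism.
\item[(H2)] If all fibres of an equivariant map $Y\to Y'$ have vanishing cohomology with compact supports, then $H[Y/G]=0$.
\item[(H3)] The quotient of a compact connected Lie group by the normalizer of a maximal torus is $\Q$-acyclic.
\end{itemize}

For a graded vector space $H$ put $\ch H=\sum_i\dim H_i\,(-u)^i\in\Z((u^{-1}))$. An additional grading by dimension vectors is recorded by monomials $x^d$. Let $\Exp(F)=\exp\big(\sum_{l\geq1}F(u^l,x^l)/l\big)$. Then $\ch\Sym(H)=\Exp(\ch H)$ for the graded symmetric algebra. For symmetric $Q$, the Donaldson--Thomas invariants $\Omega_d(u)$ are defined by
\begin{equation}\label{dt}
\sum_{d\in\N^I}\frac{(-u)^{-\Sc dd}}{\prod_i\prod_{s=1}^{d_i}(1-u^{-2s})}\,x^d=\Exp\Big(\frac1{1-u^{-2}}\sum_{d\neq0}\Omega_d(u)x^d\Big).
\end{equation}

\section{A degeneration formula for arbitrary dimension vectors}
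\noindent In this section $Q$ and $\Theta$ are arbitrary. We compute $H[Z_d/K_d]$ in two ways, first through the stable moduli spaces and then through the split quiver. Put $\mathcal M_e=H[Z_e^s/K_e]$ and $\mathcal M=\bigoplus_{e\in\Lambda}\mathcal M_e$. Let $c_e\in H^2(BK_e)$ be the class of the character $\prod_i\det$.

\begin{lem}\label{stable}
The module $\mathcal M_e$ is free of finite rank over $\Q[c_e]$, and
\[\ch\mathcal M_e=\frac{-u^{-1}}{1-u^{-2}}\,p_e(u).\]
\end{lem}
\begin{proof}
Let $K'$ be the kernel of $\prod_i\det$. Multiplication with scalars gives a finite covering $K'\times U(1)\to K_e$, and passing to it does not change rational homology. The factor $U(1)$ acts trivially on $Z_e^s$. The factor $K'$ acts with finite stabilizers and quotient $M_e^s$. Therefore $\mathcal M_e\cong H^{BM}(M_e^s)\otimes H[pt/U(1)]$, and $c_e$ acts as a non-zero multiple of the generator of $H^2(BU(1))$. Now apply Poincar\'e duality on $M_e^s$.
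\end{proof}

Let $Z_d^{(k)}\subset Z_d$ be the set of points with exactly $k$ stable summands, counted with multiplicity. Orthogonal decompositions of a fixed space form a compact set, so $\bigcup_{k'\geq k}Z_d^{(k')}$ is closed.

\begin{lem}\label{strata}
We have $H[Z_d^{(k)}/K_d]\cong\Sym^k(\mathcal M)_d$. This module is finitely generated over $H^*(BK_d)$, and each of its non-zero submodules has Krull dimension $k$.
\end{lem}
\begin{proof}
Let $Y$ be the space of points $X\in Z_d^{(k)}$ together with an unordered orthogonal decomposition into $k$ stable subrepresentations. The map $Y\to Z_d^{(k)}$ is proper. Indeed, a limit of such decompositions splits the limit point into $k$ non-zero summands, and these are stable if the limit point lies in $Z_d^{(k)}$.

By Theorem \ref{king}, a point $X$ is unitarily isomorphic to $\bigoplus_bX_b\otimes\C^{n_b}$ with pairwise non-isomorphic stable $X_b$. Its decompositions correspond to unordered orthogonal decompositions of each $\C^{n_b}$ into lines. So the fibre over $X$ is acyclic by (H3), and (H1) allows us to replace $Z_d^{(k)}$ by $Y$.

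For a multiset $\tau=\{e^1,\ldots,e^k\}$ of elements of $\Lambda$ with sum $d$, put $L_\tau=\prod_aK_{e^a}$. Let $S_\tau$ be the group permuting equal entries of $\tau$. Then
\[Y=\coprod_\tau K_d\times_{L_\tau\rtimes S_\tau}\prod_aZ_{e^a}^s,\qquad\text{hence}\qquad H[Y/K_d]=\bigoplus_\tau\Big(\bigotimes_a\mathcal M_{e^a}\Big)^{S_\tau}.\]
This is the first claim.

By Lemma \ref{stable}, $\bigotimes_a\mathcal M_{e^a}$ is free of finite rank over a polynomial subring of $H^*(BL_\tau)$ in $k$ variables. So it is zero or Cohen--Macaulay of dimension $k$ over $H^*(BL_\tau)$. The same then holds over $H^*(BK_d)$, because $H^*(BL_\tau)$ is finite over this ring. All non-zero submodules of a graded Cohen--Macaulay module have full dimension, which gives the second claim.
\end{proof}

The next argument is modelled on Atiyah's filtration by orbit dimension \cite{ati}. Similar support arguments are used for cohomological integrality in \cite{hen}.

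\begin{pro}\label{perfect}
As graded vector spaces, $H[Z_d/K_d]\cong\Sym(\mathcal M)_d$.
\end{pro}
\begin{proof}
We show by descending induction on $k$ that the connecting homomorphism
\[H[Z_d^{(k)}/K_d]\longrightarrow H\Big[\bigcup_{k'>k}Z_d^{(k')}\Big/K_d\Big]\]
vanishes. By the induction hypothesis, the target is an iterated extension of the modules $H[Z_d^{(k')}/K_d]$ with $k'>k$. By Lemma \ref{strata}, each of its non-zero submodules has dimension greater than $k$. The image has dimension at most $k$, so it is zero. The long exact sequences therefore break into short ones, and Lemma \ref{strata} gives the result.
\end{proof}

We turn to the second computation. The group $N(T)$ acts on the closed set
\[\mathcal W=\{(X,h)\in R_d\times\mathfrak t\mid f(X,h)\geq0\}.\]

\begin{pro}\label{abel}
We have
\[H_i[Z_d/K_d]\cong H_{i+k_d}[\mathcal W/T]^W\cong\big(H_{i+k_d-|d|}[\bar Z_d/T]\otimes\sgn\big)^W.\]
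\end{pro}
\begin{proof}
Let $\mathcal W'=\{(X,h)\in R_d\times\mathfrak p_d\mid f(X,h)\geq0\}$. Its fibre over $X\in Z_d$ is $\mathfrak p_d$. Its fibre over any other $X$ is a closed half-space, which has no cohomology with compact supports. By (H2), the long exact sequence and the Thom isomorphism,
\[H_{i+k_d}[\mathcal W'/K_d]\cong H_{i+k_d}[(Z_d\times\mathfrak p_d)/K_d]\cong H_i[Z_d/K_d].\]

The action map $K_d\times_{N(T)}\mathcal W\to\mathcal W'$ is proper and surjective. Its fibre over $(X,h)$ is the quotient of the centralizer of $h$, a product of unitary groups, by the normalizer of a maximal torus. So (H1) and (H3) give $H[\mathcal W'/K_d]\cong H[\mathcal W/N(T)]=H[\mathcal W/T]^W$.

Finally, the half-space argument for $T$ gives $H[\mathcal W/T]\cong H[(\bar Z_d\times\mathfrak t)/T]$, and $W$ acts on the orientation of $\mathfrak t$ by $\sgn$.
\end{proof}

Together with Lemma \ref{stable}, the two propositions yield:

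\begin{thm}\label{degen}
For every quiver and every stability we have
\[\Exp\Big(\frac{-u^{-1}}{1-u^{-2}}\sum_{d\in\Lambda}p_d(u)x^d\Big)=1+\sum_{d\in\Lambda}(-u)^{|d|-k_d}\,\ch\big(H[\bar Z_d/T]\otimes\sgn\big)^{W_d}\,x^d.\]
\end{thm}

\begin{rem}\leavevmode
\begin{itemize}
\item The formula determines every $p_d$ recursively from data attached to split quivers.
\item Suppose that $d$ is not a sum of two elements of $\Lambda$. Then we recover the description of $H^*(M_d^s)$ as the anti-invariant cohomology of the abelian quotient, see \cite{es,mar}. The weighted partitions in the MPS formula are the cycle types which appear when one averages over $W$, compare \cite{rsw}.
\end{itemize}
\end{rem}

\section{A formula for the Betti numbers}
\noindent In this section $Q$ is symmetric. Let $\Gamma$ be the multigraph on $\bar Q_0$ which has $m_{ij}$ edges between any two distinct vertices lying over $i$ and $j$. Put $S=H^*(BT)=\Q[t_a\mid a\in\bar Q_0]$.

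For a set partition $\pi$ of $\bar Q_0$, let $|\pi|$ be the number of its blocks. Let $F_\pi\subset\mathfrak t$ be the space of functions which are constant on each block. We write $\pi'\leq\pi$ if $\pi'$ refines $\pi$. After ordering the blocks, put
\[e_\pi=\prod_{B<B'}\ \prod_{\substack{\text{edges }ab\text{ of }\Gamma\\a\in B,\ b\in B'}}(t_a-t_b).\]
Up to sign this does not depend on the order, and $e_\pi$ divides $e_{\pi'}$ if $\pi'\leq\pi$.

For $B\subset\bar Q_0$, let $A(B)$ be the quotient of $\Q[t_a\mid a\in B]$ by the corresponding products for all partitions of $B$ into at least two blocks. These products are polynomials in the differences $t_a-t_b$. They have no common zero off the diagonal, as one sees by partitioning $B$ according to the values of the coordinates. Hence
\begin{equation}\label{AB}
A(B)=\Q\Big[\sum_{a\in B}t_a\Big]\otimes P(B)
\end{equation}
with a finite-dimensional graded algebra $P(B)$, which may be zero. With $J_\pi=(e_{\pi'}/e_\pi\mid\pi'<\pi)$ we have
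\[e_\pi S\Big/\sum_{\pi'<\pi}e_{\pi'}S\;\cong\; S/J_\pi\;=\;\bigotimes_{B\in\pi}A(B).\]
Choose graded complements $A_\pi$ of $\sum_{\pi'<\pi}e_{\pi'}S$ in $e_\pi S$ such that $wA_\pi=A_{w\pi}$ for all $w\in W$.

The following lemma is the abelian case of Efimov's theorem \cite{efi}. Decompositions of this kind are also known for hyperplane arrangements, see \cite{ber}. We include a proof.

\begin{lem}\label{decomp}
For every $\pi$ we have $e_\pi S=\bigoplus_{\pi'\leq\pi}A_{\pi'}$. In particular, $S=\bigoplus_\pi A_\pi$.
\end{lem}
\begin{proof}
By induction, the $A_{\pi'}$ with $\pi'\leq\pi$ span $e_\pi S$. Put $S_k=\sum_{|\pi|\geq k}e_\pi S$. For directness it suffices to show that the map
\[\varphi:\bigoplus_{|\pi|=k}S/J_\pi\longrightarrow S_k/S_{k+1},\]
given by multiplication with the $e_\pi$, is injective. By \eqref{AB}, the only possible associated prime of $S/J_\pi$ is the ideal $\mathfrak q_\pi$ of $F_\pi$. So it is enough to check injectivity after localizing at each $\mathfrak q_\pi$ with $|\pi|=k$.

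There the other summands vanish and $e_\pi$ is a unit. If $|\pi'|>k$, the common refinement $\pi''$ of $\pi$ and $\pi'$ is strictly finer than $\pi$, and $e_{\pi'}$ equals $e_{\pi''}/e_\pi$ up to a unit. Thus $S_{k+1}$ localizes to $J_\pi$, and $\varphi$ becomes an isomorphism.
\end{proof}

\begin{rem}\label{trees}
The dimension of $P(B)$ is the number of spanning trees of $\Gamma|_B$, compare \cite{ps}. Indeed, delete each edge independently with probability $z$ and sort the outcomes by their connected components. Comparing with the Hilbert series in Lemma \ref{decomp}, one finds by induction that $P(B)$ has Hilbert series $(1-z)^{1-|B|}\,\mathrm{Prob}(\Gamma|_B\text{ stays connected})$. At $z=1$ only the spanning trees contribute.
\end{rem}

We identify $H[R_d/T]$ with $S$, so that polynomials of degree $j$ lie in homological degree $2r_d-|d|-2j$. The group $N(T)$ preserves the orientations of $E$ and $R_d$, and acts on that of $T$ by $\sgn$. So as a $W$-module we have $H[R_d/T]=S\otimes\sgn$. We call $\pi$ \emph{balanced} if the dimension vectors of all its blocks lie in $\Lambda$, that is, if $\Theta$ vanishes on $F_\pi$.

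\begin{lem}\label{hom}
There is an isomorphism of graded $W$-modules
\[H[\mathcal W/T]\cong\bigoplus_{\pi\text{ balanced}}A_\pi\otimes\sgn\otimes H^{BM}_{|\pi|}(F_\pi).\]
\end{lem}
\begin{proof}
The hyperplanes $h_a=h_b$ and $\Theta(h)=0$ cut $\mathfrak t$ into relatively open cones $\sigma$. Let $\mathcal W_\sigma$ be the part of $\mathcal W$ over $\sigma$. We filter $\mathcal W$ by $\dim\sigma$ and study the associated spectral sequence, using \eqref{fdiag}.

Suppose that $\Theta>0$ on $\sigma$. Scaling $X$ gives $\mathcal W_\sigma\cong\{f=0\}\times[1,\infty)$, so $H[\mathcal W_\sigma/T]=0$.

Suppose that $\Theta\leq0$ on $\sigma$. Let $R_\sigma\subset R_d$ be spanned by the arrows $a\to b$ with $h_b\geq h_a$ on $\sigma$. Then $R_\sigma\times\sigma$ is closed in $\mathcal W_\sigma$. The complement projects to $R_\sigma\times\sigma$, and each fibre is empty or a closed solid ellipsoid with its centre removed. By (H2),
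\[H[\mathcal W_\sigma/T]\cong H[R_\sigma/T]\otimes H^{BM}(\sigma).\]
The push-forward $H[R_\sigma/T]\to H[R_d/T]=S$ is multiplication by the Euler class of $R_d/R_\sigma$. Since $Q$ is symmetric, this class is $\pm e_{\pi(\sigma)}$, where $\pi(\sigma)$ is the partition into level sets of any $h\in\sigma$.

Hence the inclusion $\mathcal W\subset R_d\times\mathfrak t$ embeds the $E^1$-page into the cellular Borel--Moore complex $S\otimes C(\mathfrak t)$. The image is the subcomplex
\[\bigoplus_{\Theta(\sigma)\leq0}e_{\pi(\sigma)}S\otimes H^{BM}(\sigma)=\bigoplus_\pi A_\pi\otimes C\big(F_\pi\cap\{\Theta\leq0\}\big).\]
The equality holds by Lemma \ref{decomp}, because $\sigma\subset F_\pi$ if and only if $\pi\leq\pi(\sigma)$. The set $F_\pi\cap\{\Theta\leq0\}$ is $F_\pi$ if $\pi$ is balanced, and a closed half-space otherwise. Thus $E^2$ is the right-hand side of the claim.

It remains to show that the spectral sequence degenerates. Match each arrow $\alpha:a\to b$ of $\bar Q$, $a\neq b$, with an arrow $\alpha^*:b\to a$, in such a way that $\alpha^{**}=\alpha$. For balanced $\pi$ put
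\[L_\pi=\{X\in R_d\mid X_{\alpha^*}=\overline{X_\alpha}\text{ for all }\alpha\text{ joining different blocks of }\pi\}.\]
This real subspace is $T$-invariant, and its class in $S$ is $\pm e_\pi$. By \eqref{fdiag}, $f$ vanishes on $L_\pi\times F_\pi$. So $L_\pi\times F_\pi$ is a closed submanifold contained in $\mathcal W$, lying over cones of dimension at most $|\pi|$.

For $s\in S$, the class $s\cdot[L_\pi\times F_\pi]$ is therefore a permanent cycle, and it is represented in $E^1$ by $\pm se_\pi\otimes[F_\pi]$. Since $A_\pi\subset e_\pi S$, these classes span $E^2$. Hence $E^2=E^\infty$. The spectral sequence is $W$-equivariant and $W$ is finite, so the claim follows.
\end{proof}

\begin{thm}\label{main}
Let $Q$ be symmetric and let $\Theta$ be arbitrary. With $\mathsf T(x^d)=(-u)^{-\Sc dd}x^d$ we have
\[\Exp\Big(\frac{-u^{-1}}{1-u^{-2}}\sum_{d\in\Lambda}p_d(u)x^d\Big)=\mathsf T\,\Exp\Big(\frac{-u}{1-u^{-2}}\sum_{d\in\Lambda}\Omega_d(u)x^d\Big).\]
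\end{thm}
\begin{proof}
For a block $B$ of dimension vector $e\neq0$, put $V_e=(A(B)\otimes\sgn)^{W_e}$. We place its polynomials of degree $j$ in degree $r_e-|e|-2j$, and we write $V=\bigoplus_eV_e$.

Let $\pi$ have blocks of dimension vectors $e^1,\ldots,e^k$, ordered so that equal ones are adjacent. Its stabilizer in $W$ is generated by $\prod_aW_{e^a}$, which fixes $e_\pi$, and by the exchanges of adjacent blocks with the same dimension vector $e$. Such an exchange multiplies $e_\pi$ by $(-1)^{r_e}$ and has sign $(-1)^{|e|}$. The product $(-1)^{r_e-|e|}$ is the Koszul sign for $V_e$. Moreover, $2\deg e_\pi=r_d-\sum_ar_{e^a}$. So for $j=\deg e_\pi+\sum_aj_a$ we have
\begin{equation}\label{degrees}
r_d-|d|-2j=\sum_a(r_{e^a}-|e^a|-2j_a).
\end{equation}

Grade $S$ by the left-hand side of \eqref{degrees}. Lemma \ref{decomp} then gives $(S\otimes\sgn)^W\cong\Sym(V)_d$. The anti-invariant polynomials are the multiples of the Vandermonde product, of degree $(k_d-|d|)/2$, by invariant ones. So their character is the coefficient of $x^d$ on the left of \eqref{dt}. It follows that
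\begin{equation}\label{chV}
\ch V_e=\Omega_e(u)/(1-u^{-2}).
\end{equation}

Now we take invariants in Lemma \ref{hom}. Only balanced $\pi$ occur, and the factor $H^{BM}_k(F_\pi)$ contributes an additional sign $-1$ to each exchange of blocks. By Proposition \ref{abel} and \eqref{degrees}, a polynomial of degree $j$ in $A_\pi$ contributes to $H_i[Z_d/K_d]$ with
\[i=2r_d-|d|-2j+k-k_d=-\Sc dd+\sum_a(r_{e^a}-|e^a|-2j_a+1).\]
Thus, up to a shift by $-\Sc dd$, the space $H[Z_d/K_d]$ is the degree $d$ part of $\Sym\big(\bigoplus_{e\in\Lambda}V_e[1]\big)$, where $[1]$ raises degrees by one. By \eqref{chV}, its character is the coefficient of $x^d$ on the right of the claim. By Proposition \ref{perfect} and Lemma \ref{stable}, it is also the coefficient on the left.
\end{proof}

By \eqref{AB} and \eqref{chV}, the $\Omega_e$ are Laurent polynomials. The number $p_d(-1)$ is the total Betti number of $M_d^s$, and $p_d(1)$ is its Euler characteristic. Put
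\[\phi_e=\sum_{l\mid e}\frac{(-1)^{l-1}}{l^2}\,\Omega_{e/l}\big((-1)^l\big).\]

\begin{cor}\label{total}
For $d\in\Lambda$ we have
\[\sum_{l\mid d}\frac{(-1)^{l-1}}{l^2}\,p_{d/l}\big((-1)^l\big)=\sum_{k\geq1}\frac1{k!}\sum_{\substack{e^1+\dots+e^k=d\\e^a\in\Lambda}}\ \prod_a\phi_{e^a}\sum_{\mathcal T}\prod_{ab\in\mathcal T}\big(-\Sc{e^a}{e^b}\big),\]
where $\mathcal T$ runs through the trees with vertex set $\{1,\ldots,k\}$. If $d$ is indivisible, the left-hand side is the total Betti number of $M^s_d$.
\end{cor}
\begin{proof}
The right-hand side of Theorem \ref{main} has the form $\mathsf T\exp\big(\sum_e\phi_e(u)x^e/(1-u^{-2})\big)$, where $\phi_e(u)$ is regular at $u=-1$ with value $\phi_e$. Expand the exponential and use
\[\mathsf T(x^{e^1}\cdots x^{e^k})=\prod_a\mathsf T(x^{e^a})\prod_{a<b}\Big(1+\big(u^{-2\Sc{e^a}{e^b}}-1\big)\Big).\]
This gives a sum over labelled graphs, whose logarithm is the sum over the connected ones. Each vertex contributes at most a simple pole at $u=-1$, and each edge contributes a zero. So if we multiply the logarithm by $1-u^{-2}$ and let $u\to-1$, only the trees remain, with the stated weights. The same operation on the left of Theorem \ref{main} gives the left-hand side of the claim.
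\end{proof}

\begin{exa}
Let $\Theta=0$ and let all $d_i=1$. By Remark \ref{trees}, the corollary counts partitions of $\Gamma$ together with a spanning tree in each block and a spanning tree of the contracted graph. These are the spanning trees of $\Gamma$ with a marked subset of edges. So the total Betti number is $2^{|d|-1}$ times the number of spanning trees of $\Gamma$.
\end{exa}

\begin{exa}
For the quiver with one vertex and $m\geq2$ loops we have $M^s_n=B_{m,n}$. Comparing coefficients of $x^2$ in Theorem \ref{main} gives
\[\sum_i\dim H^i(B_{m,2})\,t^i=\big(1+t^{4\lceil m/2\rceil-3}\big)\,\frac{1-t^{4\lfloor m/2\rfloor}}{1-t^4}.\]
For $m=2$ we have $\Omega_1=-u$, $\Omega_2=u^4$ and $\Omega_3=-u^9$. This gives $p_3=u^{20}-u^{17}+u^{16}-u^{15}$, as announced in the introduction.

By Cayley's formula, the right-hand side of Corollary \ref{total} is
\[\frac1{(m-1)n^2}\,[x^n]\exp\Big((m-1)n\sum_{e\geq1}e\,\phi_e\,x^e\Big).\]
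Moreover, $p_n(1)=0$ for $n>1$, since scaling acts on $B_{m,n}$ without fixed points. For $m=2$ and $n=1,\ldots,5$ the total Betti numbers are $1,2,4,14,56$.
\end{exa}

\begin{exa}\label{free}
Let $Q$ have a central vertex and $m$ outer vertices, each joined to the centre by one arrow in either direction. Take $\Theta=0$ and $d=(n,\ldots,n)$. In a simple representation, the map into an outer vertex is surjective and the map out of it is injective, so all maps are bijective. Hence $M^s_d$ is the irreducible $\mathrm{GL}_n(\C)$-character variety of the free group of rank $m$, and Theorem \ref{main} gives its Betti numbers.

For $m=n=2$, Corollary \ref{total} gives the total Betti number $12$. This agrees with the Poincar\'e polynomial $(1+t)^2(1+t+t^3)$ obtained from Fricke's description, in which the irreducible $\mathrm{SL}_2$-characters form the complement of the Cayley cubic in $\C^3$.
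\end{exa}

\begin{rem}
The proof is topological, and we make no claim about the weight filtration or about torsion. For non-symmetric quivers Theorem \ref{degen} still applies. There the Euler class of $R_d/R_\sigma$ no longer depends only on $\pi(\sigma)$, and we do not obtain a closed formula.
\end{rem}

\section{On the positivity of the counting polynomials}
\noindent In this section $Q$ need not be symmetric. By \cite{re06}, the number of isomorphism classes of absolutely simple representations of dimension $d$ over $\mathbb F_q$ is a polynomial $a_d(q)\in\Z[q]$. We now use $\Exp$ with $q$ in place of $u$, and the twisted product $x^d\circ x^e=q^{-\Sc de}x^{d+e}$. By \cite{mr09}, the $a_d$ are determined by
\begin{equation}\label{mr}
\mathcal A\circ\Exp\Big(\frac1{1-q}\sum_{d\neq0}a_d(q)x^d\Big)=1,\qquad\text{where }\ \mathcal A=\sum_d\frac{q^{-\Sc dd}}{\prod_i\prod_{s=1}^{d_i}(1-q^{-s})}\,x^d.
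\end{equation}

Assume that $m_{ii}\geq1$ for all $i$. Let $\bar Q^-$ be the quiver on $\bar Q_0$ which has $m_{ij}-\delta_{ij}$ numbered arrows from each vertex over $i$ to each \emph{other} vertex over $j$. The group $W$ acts on it, preserving the numbers. By a subquiver $D$ we mean a subset of the arrows together with all vertices. Put $\lambda(d)=\sum_im_{ii}d_i$. For $w\in W$ with $wD=D$ define
\[\wt(D,w)=q^{\lambda(d)}\,\frac{\det(q-w\mid\Q^{D})}{\det(q-w\mid\Q^{\bar Q_0})},\]
where $\Q^D$ is the permutation representation on the arrows of $D$. The MPS degeneration takes the following form.

\begin{lem}\label{mpscount}
The coefficient of $x^d$ in $\mathcal A$ is $\frac1{|W|}\sum_w\sum_{D=wD}\wt(D,w)$.
\end{lem}
\begin{proof}
A $w$-orbit of $l$ arrows is either absent from $D$ or contributes the factor $q^l-1$. So for every $w$-stable set $\mathcal E$ of arrows,
\begin{equation}\label{subsets}
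\sum_{D\subset\mathcal E,\ wD=D}\det(q-w\mid\Q^D)=q^{|\mathcal E|}.
\end{equation}
The quiver $\bar Q^-$ has $-\Sc dd-\lambda(d)+|d|$ arrows. By Molien's formula, the average of $1/\det(q-w\mid\Q^{\bar Q_0})$ over $W$ is $q^{-|d|}\prod_i\prod_{s=1}^{d_i}(1-q^{-s})^{-1}$. Multiplying gives the claim.
\end{proof}

The next proof is an equivariant version of Robinson's enumeration of strongly connected digraphs \cite{rob}.

\begin{pro}\label{count}
We have
\[a_d(q)=\frac{q^{\lambda(d)}}{|W|}\sum_{w\in W}\ \sum_{\substack{D=wD\\\text{strongly connected}}}\det\big(q-w\mid H_1(D,\Q)\big).\]
\end{pro}
\begin{proof}
Denote the right-hand side by $b_d(q)$. For connected $D$, the exact sequence
\[0\to H_1(D,\Q)\to\Q^D\to\Q^{\bar Q_0}\to\Q\to0\]
shows that $\wt(D,w)=q^{\lambda(d)}\det(q-w\mid H_1(D,\Q))/(q-1)$.

Call $D$ split if it is a disjoint union of strongly connected quivers. In that case let $o(D,w)$ be the number of $w$-orbits of its components. An orbit of $l$ components contributes to the weight the factor $\wt(D_0,w^l)$, with $q^l$ in place of $q$, where $D_0$ is any one of the $l$ components. The exponential formula therefore gives
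\[\mathcal S:=\sum_d\frac{x^d}{|W_d|}\sum_w\sum_{D=wD\text{ split}}(-1)^{o(D,w)}\wt(D,w)=\Exp\Big(\frac1{1-q}\sum_{d\neq0}b_d(q)x^d\Big).\]

Now let $d\neq0$ and $wD=D$. Call a strongly connected component of $D$ terminal if no arrow of $D$ leaves it. There is at least one such component. So the sum of $(-1)^{\#\text{orbits}}$ over all $w$-stable sets of terminal components is zero. We multiply this identity by $\wt(D,w)/|W|$ and sum over all $(D,w)$.

Let the chosen components have vertex set $C$, of dimension vector $d''$, and put $d'=d-d''$. Then $D$ consists of three independent $w$-stable parts: a split quiver on $C$, an arbitrary quiver on the complement of $C$, and an arbitrary set of arrows from the complement to $C$. There are $-\Sc{d'}{d''}$ possible arrows of the last kind, so by \eqref{subsets} they contribute $q^{-\Sc{d'}{d''}}$. There are $|W_d|/(|W_{d'}||W_{d''}|)$ choices of $C$.

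By Lemma \ref{mpscount}, our sum is thus the coefficient of $x^d$ in $\mathcal A\circ\mathcal S$. Hence $\mathcal A\circ\mathcal S=1$, and \eqref{mr} gives $a_d=b_d$.
\end{proof}

\begin{thm}\label{positive}
If $Q$ has a loop at every vertex, then $a_d(q)\in\N[q-1]$ for all $d$. In particular, this holds for the absolutely simple representations of a free algebra.
\end{thm}
\begin{proof}
Put $y=q-1$. Each determinant in Proposition \ref{count} is the characteristic polynomial of a real matrix of finite order. It is therefore a product of factors
\[y,\qquad y+2,\qquad y^2+(2-2\cos\vartheta)\,y+(2-2\cos\vartheta),\]
all of which have non-negative coefficients. So does $q^{\lambda(d)}=(y+1)^{\lambda(d)}$. The coefficients of $a_d$ are integers by \cite{re06}.
\end{proof}

\begin{rem}\leavevmode
\begin{itemize}
\item Positivity in $q-1$ was proved in \cite{mr15} for the semisimple representations of free groups.
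\item The loops cannot be omitted. Take the quiver of Example \ref{free} with $m=n=2$. The semisimple pairs of invertible $2\times2$ matrices are parametrized by three traces and two non-zero determinants, and the reducible ones by $\Sym^2(\mathbb G_m^2)$. Hence, as in \cite{mr15},
\[a_d(q)=(q-1)^2q^3-(q-1)^2(q^2+1)=y^5+2y^4+y^3-y^2.\]
\end{itemize}
\end{rem}

\begin{thebibliography}{99}
\bibitem{ati} M. F. Atiyah, \emph{Elliptic operators and compact groups}, Lecture Notes in Math. 401, Springer, 1974.
\bibitem{ber} A. Berget, Products of linear forms and Tutte polynomials, European J. Combin. 31 (2010).
\bibitem{eg} D. Edidin, W. Graham, Equivariant intersection theory, Invent. Math. 131 (1998).
\bibitem{efi} A. I. Efimov, Cohomological Hall algebra of a symmetric quiver, Compos. Math. 148 (2012).
\bibitem{es} G. Ellingsrud, S. A. Str\o mme, On the Chow ring of a geometric quotient, Ann. of Math. 130 (1989).
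\bibitem{frw} U. A. First, Z. Reichstein, B. Williams, On the number of generators of an algebra over a commutative ring, Trans. Amer. Math. Soc. 375 (2022).
\bibitem{flr} C. Florentino, S. Lawton, D. Ramras, Homotopy groups of free group character varieties, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017).
\bibitem{fr} H. Franzen, M. Reineke, Semistable Chow--Hall algebras of quivers and quantized Donaldson--Thomas invariants, Algebra Number Theory 12 (2018).
\bibitem{gw} W. S. Gant, B. Williams, Spaces of generators for the $2\times2$ complex matrix algebra, arXiv preprint.
\bibitem{hen} L. Hennecart, Cohomological integrality for weakly symmetric representations of reductive groups, arXiv preprint, 2024.
\bibitem{kin} A. D. King, Moduli of representations of finite-dimensional algebras, Quart. J. Math. 45 (1994).
\bibitem{ks} M. Kontsevich, Y. Soibelman, Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants, Commun. Number Theory Phys. 5 (2011).
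\bibitem{mps} J. Manschot, B. Pioline, A. Sen, Wall crossing from Boltzmann black hole halos, J. High Energy Phys. 07 (2011), 059.
\bibitem{mar} S. Martin, Symplectic quotients by a nonabelian group and by its maximal torus, arXiv:math/0001002.
\bibitem{mere} S. Meinhardt, M. Reineke, Donaldson--Thomas invariants versus intersection cohomology of quiver moduli, J. Reine Angew. Math. 754 (2019).
\bibitem{mr09} S. Mozgovoy, M. Reineke, On the number of stable quiver representations over finite fields, J. Pure Appl. Algebra 213 (2009).
\bibitem{mr15} S. Mozgovoy, M. Reineke, Arithmetic of character varieties of free groups, Internat. J. Math. 26 (2015).
\bibitem{ps} A. Postnikov, B. Shapiro, Trees, parking functions, syzygies, and deformations of monomial ideals, Trans. Amer. Math. Soc. 356 (2004).
\bibitem{re03} M. Reineke, The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli, Invent. Math. 152 (2003).
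\bibitem{re06} M. Reineke, Counting rational points of quiver moduli, Int. Math. Res. Not. (2006).
\bibitem{re08} M. Reineke, Moduli of representations of quivers, in: \emph{Trends in representation theory of algebras and related topics}, Eur. Math. Soc., 2008.
\bibitem{rsw} M. Reineke, J. Stoppa, T. Weist, MPS degeneration formula for quiver moduli and refined GW/Kronecker correspondence, Geom. Topol. 16 (2012).
\bibitem{rob} R. W. Robinson, Counting labeled acyclic digraphs, in: \emph{New directions in the theory of graphs}, Academic Press, 1973.
\bibitem{wei} T. Weist, On the Euler characteristic of Kronecker moduli spaces, arXiv preprint, March 2012.
\end{thebibliography}

\end{document}
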